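\documentclass[aps,prb,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}

\begin{document}
\title{Fractal Density of States in the Energy Gap of Phase-Biased Andreev Billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the Bogoliubov--de Gennes levels of a chaotic billiard with several superconducting contacts at large Fermi wave number $k$. We prove that, if the superconducting phases wind around the origin, every fixed fraction of the expected energy gap contains $k^{\delta+o(1)}$ levels, where $2\delta+1$ is the dimension of the set of trapped trajectories. If the phases do not wind the gap is hard, and we determine its size.
\end{abstract}
\maketitle

\section{Introduction}

A superconductor removes low-lying excitations from a normal conductor attached to it. A disordered film acquires a gap \cite{McMillan}, and random matrix theory predicts the same for a chaotic cavity \cite{Melsen}. Lodder and Nazarov \cite{LN} quantized the individual trajectories of a billiard bounded by four circular arcs. They found an exponentially small density of states near the Fermi level, and conjectured that diffraction empties it completely below an energy of order $\hbar v_{\rm F}/(L_{\rm system}\ln k_{\rm F}L_{\rm system})$. Several approximate theories have since supported this conjecture \cite{Ehrenfest}, also for two contacts with a phase difference \cite{Kuipers}. Silvestrov \cite{Silvestrov} has argued that the size of the gap is set by rare, weakly unstable trajectories.

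A separate line of work concerns three or more superconductors with phases $\phi_j$. Van Heck, Mi and Akhmerov \cite{vanHeck} proved that a level can reach zero energy only if the points $e^{i\phi_j}$ surround the origin, which they called a {\it discrete vortex}. In random matrix models and in metallic junctions the gap can then indeed close \cite{vanHeck,Padurariu}.

For a clean billiard with wide contacts the two pictures conflict. A trajectory has two ends, so it sees only two phases and cannot detect a vortex. Unless two phases are opposite, quantizing trajectories gives exponential suppression with or without a vortex. One would therefore expect the gap to survive in the semiclassical limit.

To decide the question we study the full Bogoliubov--de Gennes equation in a class of hard-wall billiards that includes the shape of Ref.~\cite{LN}. Near a trapped trajectory, the contact through which an electron leaves and the one through which it entered are functions of two conjugate variables. The quantization rule then becomes an operator equation. A vortex gives this equation a nonzero index, and so forces it to have solutions.

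In short, a vortex fills the gap with $k_{\rm F}^{\delta+o(1)}$ levels, where $0<\delta<1$ is fixed by the dimension of the trapped set. Without a vortex the same energy range is empty. A law with this exponent is familiar for scattering resonances. There it is a theorem as an upper bound \cite{Sjostrand,NSZ}, while the matching lower bound rests on numerical work \cite{LSZ} and solvable models \cite{NZ}. For Andreev levels we prove both bounds. Section~\ref{theory} lists the standard theorems we use and derives the basic equations. The results are stated and proved in Sec.~\ref{results}, and Sec.~\ref{conclusions} concludes.

\section{The equations for the Andreev levels}
\label{theory}

We put $\hbar=v_{\rm F}=1$, keep the billiard fixed, and write $k=k_{\rm F}$, $h=1/k$, $T=\ln k$. Constants $c,C>0$ do not depend on $k$. The sign $\asymp$ means equality up to such constant factors, and $\simeq$ means equality up to $O(h^c)$.

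The electrons move in the plane outside $m\ge3$ disjoint, unbounded, convex hard walls, which are smooth and are straight outside a bounded region. The shortest segments between neighbouring walls, called necks, separate a bounded cavity from $m$ leads that end in wedges. Near the closed cavity the walls coincide with $m$ disjoint compact bodies of positive curvature. We assume that none of these bodies meets the convex hull of two others, and that all rays trapped among them lie in the cavity. Reflections in a lead push a ray away from the neck, so a ray that leaves the cavity never returns.

In lead $j$ the pair potential is $\Delta=a({\bf r})e^{i\phi_j}$. The function $a\ge0$ is smooth and independent of $k$. It vanishes near the closed cavity and is a positive constant far away. The Andreev levels are the eigenvalues of
\begin{equation}
{\cal H}=\begin{bmatrix}H_0&\Delta\\ \Delta^*&-H_0\end{bmatrix},\qquad H_0=\frac{-\nabla^2-k^2}{2k},
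\end{equation}
with Dirichlet boundary conditions. In the cavity and in lead $j$, any scalar function $w$ satisfies
\begin{equation}
\sigma_z{\cal H}\,(w\,e_j^\pm)=[(H_0\mp ia)w]\,e_j^\pm,\qquad e_j^\pm=2^{-1/2}(1,\mp ie^{-i\phi_j}).
\label{split}
\end{equation}
A wave that decays in lead $j$ thus has the spinor $e_j^+$ if it leaves the cavity and $e_j^-$ if it enters. In the normal region the spinor rotates as $e^{iE\sigma_zt}$. A time $t$ before leaving, or after entering, it is proportional to $(1,\zeta_j^\pm(t))$, where
\begin{equation}
\zeta_j^\pm(t)=\mp i\exp(-i\phi_j\pm2iEt).
\end{equation}
The rule used in Ref.~\cite{LN} is the equal-phase case of $\zeta_j^+(t_+)=\zeta_i^-(t_-)$.

Let $\lambda>0$ be the infimum of the Lyapunov exponents of the periodic orbits. Measuring phase differences in $[0,\pi]$, we define
\begin{equation}
\theta=\pi-\max_{i,j}|\phi_i-\phi_j|,\qquad E_*=\frac{\theta\lambda}{2\ln k}.
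\end{equation}
We assume throughout that no two phases are opposite, so that $\theta>0$. For fixed $x<1$ there is then a $\gamma>0$ such that, for large $k$,
\begin{equation}
|\zeta_j^+(t_+)-\zeta_i^-(t_-)|\ge\gamma\quad\text{if}\quad |E|\le xE_*,\quad 0\le t_\pm\le \frac{T}{2\lambda}+C.
\label{mismatch}
\end{equation}

{\it Classical motion.} Let $g^t$ be the billiard flow at unit speed and $K$ the set of points that escape in neither time direction. Near $K$ all reflections are transversal. After gluing at the walls, $g^t$ is a smooth flow there. The set $K$ is hyperbolic, and its orbits are coded by all sequences of walls without immediate repetition \cite{Ikawa}.

Let $J_t(z)$ be the unstable stretching factor at $z\in K$. Near $K$, let $d_+$ be the distance to the points that never leave and $d_-$ the distance to those that never entered. Then $\varrho=\max(d_+,d_-)$ is comparable to the distance to $K$. We use the following standard facts \cite{hyperbolic}.

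(C1) A ray segment that starts at $z'$ and stays near $K$ for a time $t$ follows the orbit of some $z\in K$. One has $\|dg^t(z')\|\le CJ_t(z)$ and $d_\pm(g^tz')\asymp J_t(z)^{\pm1}d_\pm(z')$. Since any itinerary can be closed by adding at most one wall, $ce^{\lambda t}\le J_t\le Ce^{Ct}$.

(C2) The set $K$ has local product structure, with H\"older continuous stable and unstable directions. Its intersection with a cross section $\Sigma$, which we place in the middle of the flights, has equal Hausdorff and box dimensions. We call this dimension $2\delta$. It satisfies $0<\delta<1$.

We also need a uniform version of the Wada property of the exits \cite{Wada}.

(C3) Every short unstable arc centred on $K$ contains, for each $j$, a subarc of comparable length whose points all leave through lead $j$. The same holds for stable arcs and entrances.

By (C1) it suffices to check (C3) for arcs of one fixed length. By the coding, such an arc crosses the stable manifold of the orbit that bounces along neck $j$. The points just to one side of the crossing leave through that neck. Compactness of $K$ makes the length of this subarc uniform.

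We fix $t_0$ and $\Lambda$ such that the map $G=g^{t_0}$ satisfies, near $K$,
\begin{equation}
2d_\pm\le d_\pm\circ G^{\pm1}\le\Lambda d_\pm .
\label{double}
\end{equation}

{\it Wave propagation.} Put $V(t)=e^{-itH_0}$ and $U(t)=e^{-it(H_0-ia)}$. For a small $\epsilon>0$, which is sent to zero last, let
\begin{equation}
r_0=h^{1/2-\epsilon},\qquad r=h^{1/2-2\epsilon},\qquad s=6\epsilon T/\lambda .
\end{equation}
Note that $J_s\ge ck^{6\epsilon}$. A {\it cutoff} is the Weyl quantization of a real function on phase space whose $n$th derivatives are $O(r_0^{-n})$. Near a transversal reflection we first move into the interior with $V(t)$. A state {\it lives on} a set if a cutoff to the $Cr_0$-neighbourhood of the set reproduces it up to $O(h^\infty)$. We use three standard facts.

(S1) Along transversally reflected rays and for bounded times, $V(t)$ is a Fourier integral operator. Cutoffs obey Egorov's theorem, and a state living on a set is mapped to one living on its image \cite{Zworski}. The last statement can be iterated $O(T)$ times, with a widening by $Cr_0$ at each step.

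(S2) Consider a state within a distance $b\ge r_0$ of a ray in $K$. By Taylor expansion of phase and amplitude in (S1), $V(t)$ acts on it as the quantized linearized flow, up to a phase and an error $O(b^3/h)$ per unit time. For $b=h^{1/2-O(\epsilon)}$ and times $O(T)$, the total error is $O(h^{2/5})$. The longitudinal motion is free. For the transverse motion we use canonical variables $y,p$ in units of $\sqrt h$, with $[y,p]=i$, such that the $y$ axis is unstable and the $p$ axis stable. They evolve as $(y,p)\mapsto\pm(J_ty,p/J_t)$.

(S3) Let the cutoff $X$ be supported in a fixed compact set of points whose rays go to infinity in lead $j$ without meeting another superconductor. For $0\le t\le T^2$ and up to $O(h^\infty)$, the operator $U(t)X$ has norm at most $Ce^{-ct}$, vanishes in the other superconductors, and is annihilated by cutoffs supported sufficiently close to $K$.

For bounded times (S3) is the Melrose--Sj\"ostrand propagation theorem \cite{MS,Hormander}, which covers grazing rays. For convex walls its generalized rays are the ordinary ones. After a bounded time the wave moves outwards in a straight wedge with constant $a$. There it is given by free propagation and the method of images, with the damping factor $e^{-at}$. The time reverse of (S3) holds for $U(t)^*$.

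{\it Transport of an eigenfunction.} Let ${\cal H}\psi=E\psi$ with $\|\psi\|=1$ and $|E|\le xE_*$, where $x<1$. Take $X$ as in (S3) and put $w=\int_0^{T^2}U(t)Xf\,dt$. Then $\|w\|\le C\|f\|$, and Eq.~(\ref{split}) gives ${\cal H}(we_j^+)\simeq-i(Xf)e_j^-$. Taking the scalar product with $\psi$, we obtain
\begin{equation}
\|X\,(e_j^-)^\dagger\psi\|\le C/T .
\label{exit}
\end{equation}
The same holds for $(e_i^+)^\dagger\psi$ on rays that come from lead $i$.

Since $\|H_0\psi\|\le C$, the state $\psi$ lives at unit speed up to an error $O(h^{1/2})$. Let $\mu$ be its positive, $2\times2$ matrix-valued Husimi measure near $K$, patched together from finitely many charts and projected to unit speed. We write $\mu(b)=\int{\rm tr}(b\,d\mu)$, and identify sets with their indicator functions.

For every fixed small $\rho>0$ we claim that
\begin{equation}
\mu(\varrho\le\rho)\to1\qquad(k\to\infty).
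\label{conc}
\end{equation}
Far out in the leads the two terms of ${\cal H}$ anticommute, so ${\cal H}^2\ge a^2$ there. A slowly varying spatial cutoff then shows that no mass escapes to infinity. Consider any limit of the phase space distribution of $\psi$. By Eq.~(\ref{split}) and the propagation theorem, its support is a union of rays \cite{MS,GL}.

A ray that escapes in both directions has an interior point at which Eq.~(\ref{exit}) and its time reverse both apply. The spinors $e_j^-$ and $e_i^+$ are independent because $\theta>0$, so this ray lies outside the support. Near $K$ the limit measure is finite and invariant. It therefore vanishes on the wandering rays that are trapped in one direction only. This proves Eq.~(\ref{conc}).

Now suppose that the rays through the support of a cutoff $X$ have stayed near $K$ during the preceding time $t=O(T)$. Duhamel's formula and (S1) give
\begin{equation}
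XV(t)\psi\simeq Xe^{-iE\sigma_zt}\psi .
\label{duhamel}
\end{equation}
Let $b$ be a matrix function supported near $K$, bounded by $CT$ and with Lipschitz constant at most $CT/r$. Smoothing $b$ on the scale $r_0$ changes it by $O(Th^\epsilon)$. Egorov's theorem and Eq.~(\ref{duhamel}) then give, for bounded $t$,
\begin{equation}
\mu\big(e^{-iE\sigma_zt}(b\circ g^t)e^{iE\sigma_zt}\big)\simeq\mu(b).
\label{transport}
\end{equation}

We use this equation to carry the boundary condition (\ref{exit}) inwards. Fix small constants $\rho_0\gg\rho_1\gg\rho_2$ and a smooth nonincreasing function $\chi$, equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. Define exit and entrance times by
\[
t_\pm=t_0\sum_{n\ge0}\chi(d_\pm\circ G^{\pm n}/\rho_0),
\]
where the sum stops at its first vanishing term. For $\varrho\le\rho_0$ we have $t_\pm\circ G=t_\pm\mp t_0$. By (C1), $t_\pm\le\lambda^{-1}\ln(1/d_\pm)+C$ and $|\nabla t_\pm|\le C/d_\pm$.

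Let $j_\pm$ be the leads of exit and entrance, which are locally constant where $d_\pm>0$. Let $\Pi_\pm$ project on the spinor orthogonal to $(1,\zeta^\pm_{j_\pm}(t_\pm))$. For a bounded scalar $f$ with Lipschitz constant $O(1/r)$, supported in $\{d_\pm\ge cr,\ \varrho\le2\rho_1\}$, Eq.~(\ref{transport}) becomes $\mu((f\circ G-f)\Pi_\pm)\simeq0$. Put
\[
q_\pm=\frac{d_\pm}{\max(d_\mp,r)},\qquad
{\cal S}_\pm=\{M^{-1}\le q_\pm\le M,\ \varrho\le\rho_1\},\qquad M=8\Lambda^3 .
\]
By Eq.~(\ref{double}), $G$ multiplies $q_+$ by a factor between 2 and $\Lambda^2$.

Choose $f=\alpha(q_+)\chi(d_-/\rho_1)\chi(d_+/\rho_1)$, where $\alpha$ rises linearly from 0 at $1/(2M)$ to 1 at $2M$ and is constant elsewhere. Where $d_+\le\rho_1/\Lambda$ we have $f\circ G-f\ge c\,1_{{\cal S}_+}$. On the rest of the support $t_+$ is bounded, so Eq.~(\ref{exit}) shows that $\Pi_+$ has mass $O(T^{-2})$ there. Together with the time-reversed argument, this gives the first of the bounds
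\begin{equation}
\mu(1_{{\cal S}_\pm}\Pi_\pm)\le C/T^2,\qquad \mu({\cal S}_+\cap{\cal S}_-)\le C/T^2 .
\label{sections}
\end{equation}
The second follows because $\Pi_++\Pi_-\ge c$ on the intersection, by Eq.~(\ref{mismatch}).

Next we use a logarithmic escape function, as in Ref.~\cite{Sjostrand}. Let
\[
f=[1-\chi(2q_+)]\max\{0,\ln(\rho_2/d_+)\},\qquad {\cal A}=\{r/(2\Lambda^2)\le\varrho\le r\}.
\]
The difference $f-f\circ G$ is at least $\ln2$ on $\{q_+\ge1,\ \varrho\le\rho_2/2\}$. It can be negative only on $\{1/(2\Lambda^2)\le q_+\le1,\ d_+\le\rho_2\}$, and there it is $O(T)$. Points of this last set lie in ${\cal S}_+\cap{\cal S}_-$ if $d_-\ge r$, and in ${\cal A}$ otherwise.

We apply Eq.~(\ref{transport}) to $f$ and to its time reverse. Every point with $\varrho\ge r$ has $q_+\ge1$ or $q_-\ge1$. Equations (\ref{conc}) and (\ref{sections}) therefore give
\begin{equation}
1-o(1)\le\mu(\varrho\le r)+CT\mu({\cal A}).
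\label{core}
\end{equation}
The constants in Eqs.~(\ref{sections}) and (\ref{core}) do not depend on $\epsilon$.

{\it The matching equation.} Equation (\ref{core}) says that every low level has weight very close to $K$. There the exit depends on $y$ and the entrance on $p$, so the quantization rule has to be solved as an operator equation on $L^2(\mathbb R)$. Below, the index $+$ marks functions of $y$ and the index $-$ functions of $p=-i\partial_y$.

A set is $\nu$-porous if every interval contains a subinterval of relative length $\nu$ that avoids it. By (C3), the traces of $K$ on short unstable and stable arcs are uniformly porous. Let ${\cal C}_\pm$ be $\nu$-porous, and put $D_+={\rm dist}(y,{\cal C}_+)$ and $D_-={\rm dist}(p,{\cal C}_-)$. We use the fractal uncertainty principle of Bourgain and Dyatlov \cite{BD}, in its form for unbounded porous sets \cite{DJN}. After a dilation it reads
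\begin{equation}
\|1_{D_+\le v}\,1_{D_-\le v'}\|\le C(vv')^\beta\qquad(v,v'>0),
\label{fup}
\end{equation}
where $C,\beta>0$ depend only on $\nu$.

{\bf Lemma.} {\it Let ${\cal C}_\pm$ be compact and $\nu$-porous. Let $\Phi_\pm$ be locally constant off ${\cal C}_\pm$, with values in sets $Z_\pm$ of at most $m$ points on the unit circle, where ${\rm dist}(Z_+,Z_-)\ge\gamma$. Suppose that the chord from $\Phi_+(-\infty)$ to $\Phi_+(\infty)$ crosses the chord from $\Phi_-(-\infty)$ to $\Phi_-(\infty)$. Then for each $0<\kappa<1$ there are a number $W$, depending only on $\kappa,\nu,\gamma,m$, and a unit vector $u$ such that}
\begin{equation}
\|(\Phi_+-\Phi_-)u\|\le6\kappa,\qquad \|1_{D_\pm\notin[1/W,W]}\,u\|\le9\kappa .
\label{match}
\end{equation}

To prove this, choose $0\le\chi_v^\pm\le1$, equal to 1 for $D_\pm\le v$ and to 0 for $D_\pm\ge2v$, and smooth on the scale $v$. Bounded functions of $y$ and of $p$ that are smooth on scales $v$ and $v'$ have a commutator of norm $O(1/vv')$. With $v_0<1/4$ to be chosen last, put
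\[
f_\pm=\Phi_\pm(1-\kappa\chi_1^\pm)(1-\chi_{v_0}^\pm),\qquad F=f_+(y)-f_-(p).
\]
The functions $f_\pm$ are smooth, and constant near $\pm\infty$. Such an operator is Fredholm if its symbol does not vanish on the boundary of a large square. Its index is then, up to sign, the winding number of the symbol there (Ref.~\cite{Hormander}, Sec.~19.3).

Here $f_+$ and $f_-$ are paths in the unit disc, each avoiding the end points of the other. The end points are extreme points of the disc, so this remains true when the paths are deformed linearly into the two chords. For crossing chords the symbol maps the square onto a parallelogram around 0. The index is thus $\pm1$, and $F$ or $F^*$ has a normalized null vector $u$. Suppose first that $Fu=0$. We localize $u$ in two steps, with constants independent of $v_0$.

The first step is to show that, for large $Q$,
\begin{equation}
\|Fw\|\ge c\kappa\|w\|\quad\text{if $w$ is supported in $\{D_+\ge Q^3\}$.}
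\label{elliptic}
\end{equation}
For $\zeta\in Z_+$ let $\pi_\zeta=1_{\Phi_+=\zeta}(1-\chi_Q^+)$, which is smooth on the scale $Q$. Then $w=\sum\pi_\zeta w$ and $f_+w=\sum\zeta\pi_\zeta w$. Take functions of $p$, smooth on the scale 1, with $\alpha_1^2+\alpha_2^2=1$, where $\alpha_1$ is supported in $D_-\le1$ and $\alpha_2$ in $D_-\ge1/2$. The following relations hold up to $O(\|w\|/Q)$.

On the one hand, $\|\alpha_1f_+w\|\ge\|\alpha_1w\|$, while $|f_-|\le1-\kappa$ on the support of $\alpha_1$. Hence $\|\alpha_1Fw\|\ge\kappa\|\alpha_1w\|$. On the other hand, $\pi_\zeta\alpha_2Fw=(\zeta-f_-)\alpha_2\pi_\zeta w$, and $|\zeta-f_-|\ge\gamma/2$. Summing over $\zeta$ gives $\|\alpha_2w\|\le C\|Fw\|$. Together these prove Eq.~(\ref{elliptic}).

The second step is to construct a cutoff that almost commutes with $F$. Let $v_l=Q^{3l}$ and $\bar\chi=n^{-1}\sum_{l=1}^n\chi^+_{v_l}$. In the commutator with $\chi^+_{v_l}$ we split
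\[
f_-=f_-(1-\chi^-_{Q/v_l})+f_-\chi^-_{1/(Qv_l)}+f_-\omega_l,\qquad \omega_l=\chi^-_{Q/v_l}-\chi^-_{1/(Qv_l)} .
\]
The first term is smooth on the scale $Q/v_l$ and contributes $O(1/Q)$. The second contributes $O(Q^{-\beta})$, by Eq.~(\ref{fup}). The $\omega_l$ have disjoint supports, so $\|\sum_l\chi^+_{v_l}f_-\omega_l\|\le\sqrt n$, and likewise in the opposite order. Therefore
\[
\|[\bar\chi,F]\|\le2n^{-1/2}+C(Q^{-1}+Q^{-\beta}).
\]

We now apply Eq.~(\ref{elliptic}) to $w=(1-\bar\chi)u$. For large $n$ and $Q$ it gives $\|1_{D_+>2v_n}u\|\le\kappa$, and by symmetry the same holds for $D_-$. Finally we choose $v_0$ so small that Eq.~(\ref{fup}) implies $\|1_{D_\pm\le2v_0}u\|\le2\kappa$. Then $\|(\Phi_\pm-f_\pm)u\|\le3\kappa$, and Eq.~(\ref{match}) follows.

If instead $F^*u=0$, the same argument gives $\|(\Phi_+^*-\Phi_-^*)u\|\le6\kappa$. The vector $\Phi_+^*u$ then satisfies Eq.~(\ref{match}). This proves the lemma.

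\section{Results and discussion}
\label{results}

Since no two phases are opposite, there are two possibilities. Either three of the points $e^{i\phi_j}$ form a triangle with the origin in its interior, which is a discrete vortex, or all of them lie in an open half circle.

{\bf Theorem 1.} {\it Suppose that the phases form a discrete vortex. For fixed $-1<x_1<x_2<1$, the number $N$ of eigenvalues of ${\cal H}$ in $I=[x_1E_*,x_2E_*]$ satisfies}
\begin{equation}
\lim_{k\to\infty}\frac{\ln N}{\ln k}=\delta .
\label{weyl}
\end{equation}

{\bf Theorem 2.} {\it Suppose that the phases lie in an open half circle. Then the distance $E_g$ from zero to the spectrum of ${\cal H}$ satisfies $E_g/E_*\to1$.}

We denote by $P_I$ the spectral projection of ${\cal H}$ on $I$.

{\it Upper bound in Theorem 1.} By Eq.~(\ref{core}), each eigenfunction with $E\in I$ has $\mu(\varrho\le r)\ge c/T$. We average Eq.~(\ref{transport}) over a bounded time interval. This shows that a Husimi mass of at least $c/T$ lies within $Cr$ of the middle parts of the trapped flights.

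By (C2) this region is covered by $r^{-2\delta-o(1)}$ tubes. In each tube the position lies in a strip of area $O(r)$ and the direction in a sector of angle $O(r)$. Let $\chi_0$ be a fixed smooth function that vanishes near the walls and equals 1 near the strips. After widening the strips and sectors by $r$, the mass in one tube is at most $\|1_{\rm strip}({\bf r})1_{\rm sector}(-i\nabla)\chi_0\psi\|^2+O(h^\infty)$.

The operator $(H_0+i)\chi_0P_I$ is uniformly bounded, and here $H_0$ may be read as the operator in the empty plane. The mass in one tube, summed over the eigenfunctions, is thus bounded by a squared Hilbert--Schmidt norm,
\[
C\|1_{\rm strip}1_{\rm sector}(H_0+i)^{-1}\|_{\rm HS}^2\le Cr\int_{\rm sector}\frac{d^2q}{1+(q^2-k^2)^2/4k^2}\le Cr^2k .
\]
Hence $N\le CTk\,r^{2-2\delta-o(1)}=k^{\delta+O(\epsilon)}$.

{\it Lower bound in Theorem 1.} Let $E$ be the centre of $I$ and $w_0/T$ its half width. Number the leads so that 1, 2 and 3 form the vortex. We shall attach an approximate eigenfunction to each of $k^{\delta-O(\epsilon)}$ points of $K\cap\Sigma$.

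Fix large constants $C_1\ll C_2$, independent of $\epsilon$, and a time $t_1$ much shorter than any flight. Call $z\in K\cap\Sigma$ {\it good} if $g^tz$ stays at least $k^{C_2\epsilon}\sqrt h$ away from $z$ for $t_1/2\le|t|\le3C_1s$. By the closing lemma \cite{hyperbolic}, every other point lies within $k^{O(\epsilon)}\sqrt h$ of a periodic orbit of period $O(s)$. There are only $k^{O(\epsilon)}$ such orbits. A maximal $r$-separated subset of $K\cap\Sigma$ therefore contains $k^{\delta-O(\epsilon)}$ good points.

Let $z$ be one of them. Consider its unstable arc $|y|\le L$ and its stable arc $|p|\le L$, where $L$ is a large constant. Let $\tau_\pm$ be the forward and backward times at which these arcs reach a fixed small macroscopic length. By (C1), $cT\le\tau_\pm\le T/(2\lambda)+C$. We abbreviate $\zeta_j^\pm=\zeta_j^\pm(\tau_\pm)$.

By (C3) the unstable arc has subarcs of length at least $cL$ that leave through leads 1 and 2. Between their midpoints, let ${\cal C}_+$ be the trace of $K$, and put $\Phi_+(y)=\zeta_j^+$ if the point $y$ leaves through lead $j$. Beyond the midpoints we continue $\Phi_+$ by constants. We define ${\cal C}_-$ and $\Phi_-$ on the stable arc in the same way, using entrances from leads 1 and 3.

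At $E=0$ we have $\zeta_i^-=-\zeta_i^+$. The vortex condition puts $\zeta_3^-$ on the shorter arc between $\zeta_1^+$ and $\zeta_2^+$, whereas $\zeta_1^-$ is on the longer one. So the chords $\zeta_1^+\zeta_2^+$ and $\zeta_1^-\zeta_3^-$ cross. By Eq.~(\ref{mismatch}) they keep crossing as the energy moves from 0 to $E$.

The lemma now supplies $u$ and $W$ for a small $\kappa$. Since $W$ does not depend on $L$, we may take $L\gg W$. Then $\Phi_\pm$ describe the true exits and entrances wherever $D_\pm\le2W$.

Put $\tilde u=\chi(|y|/L)\chi(|p|/L)u$, which equals $u+O(\kappa)$. Let $u_j^\pm$ be the part of $\chi^\pm_W(1-\chi^\pm_{1/(2W)})\tilde u$ that belongs to lead $j$. These functions lie in a bounded set of Schwartz functions, independent of $k$ and $z$. By Eq.~(\ref{match}), the spinors $\xi^\pm=\sum_ju_j^\pm\,(1,\zeta_j^\pm)$ satisfy
\begin{equation}
\|\xi^+-\xi^-\|\le C\kappa,\qquad \|\xi^\pm\|^2=2+O(\kappa).
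\label{xi}
\end{equation}

To a transverse function $u$ we associate the wave packet $\varphi_u$ at $z$ that is a Gaussian of width $\sqrt h$ along the ray, cut off away from the walls. From it we form the short beam
\[
Bu=h^{-1/4}\int\eta(t)V(t)\varphi_u\,dt,
\]
where $\eta\ge0$ is a smooth bump supported in $|t|<t_1/4$. For $|t|\le2C_1s$ we then have
\begin{equation}
\langle Bu',V(t)Bu\rangle=[A(t)\langle u',u\rangle+o(1)]\,1_{|t|\le t_1}+O(h^\infty),
\label{corr}
\end{equation}
with $A$ a positive multiple of the autocorrelation of $\eta$. For $|t|>t_1$ this holds because $z$ is good. For $|t|\le t_1$ the motion is free. In terms of the scaled momentum deviations, $H_0=h^{-1/2}p_\parallel+(p_\parallel^2+p_\perp^2)/2$, and integration over $p_\parallel$ gives Eq.~(\ref{corr}).

We now propagate $\xi^+$ into the future and $\xi^-$ into the past. Put
\[
\Theta^\pm(t)=e^{iE\sigma_zt}V(t)B\xi^\pm\qquad(-s\le\pm t\le\tau_\pm).
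\]
For later times let $\Theta^+(t)=U(t-\tau_+)\Theta^+(\tau_+)$. For earlier times continue $\Theta^-$ in the same way with $U^*$.

Each part $u_j^+$ ends up in its own lead. By (S2), at time $s$ its beam lives within $CTr_0$ of the classical image of the support of $u_j^+$, smeared along the flow. The error is $O(h^{2/5-1/4})$. From then on we use (S1). By (C1), the accumulated widening at a time $t\le\tau_+$ is at most $T^Cr_0J_t/J_s$, which is $o(J_t\sqrt h)$. The image itself has $d_+\asymp J_t\sqrt h$, so the widening does not change the exit.

At $t=\tau_+$ this part of the beam therefore lives in a fixed compact set of points that leave through lead $j$. Its spinor is then proportional to $e_j^+$, and (S3) applies. The same reasoning holds for $\Theta^-$. By Eq.~(\ref{split}),
\[
({\cal H}-E)\Theta^\pm\simeq i\sigma_z\partial_t\Theta^\pm-E\,\Theta^\pm1_{\pm t>\tau_\pm}.
\]

Let $\vartheta(t)$ rise linearly from 0 at $t=-s$ to 1 at $t=s$ and be constant elsewhere. Define
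\[
\Psi=\int_{-T^2}^{T^2}[\vartheta\Theta^++(1-\vartheta)\Theta^-]\,dt,\qquad \Xi=\int_{-s}^s\Theta^+dt .
\]
The tails decay exponentially, so $\|\Psi\|=O(T)$. Integration by parts gives
\[
({\cal H}-E)\Psi=-\frac{i\sigma_z}{2s}\int_{-s}^s(\Theta^+-\Theta^-)\,dt+O(1/T).
\]
The times $|t|>C_1s$ contribute negligibly to $\langle\Xi,\Psi\rangle$. Indeed, $\Xi$ lives within $e^{Cs}r_0$ of $K$, and for large $C_1$ the beams at those times are much farther from $K$. Equations (\ref{xi}) and (\ref{corr}) now give, for large $k$,
\begin{equation}
\|({\cal H}-E)\Psi\|\le C\kappa s^{-1/2},\qquad \|\Xi\|^2\le Cs,\qquad |\langle\Xi,\Psi\rangle|\ge cs,
\label{quasi}
\end{equation}
with $c$ and $C$ independent of $\kappa$.

By the spectral theorem, $\|(1-P_I)\Psi\|\le C\kappa T/(w_0\sqrt s)$. Hence $|\langle P_I\Xi,\Psi\rangle|\ge cs-C\kappa T/w_0$. We fix $\kappa\ll\epsilon w_0$ and conclude that $\|P_I\Xi\|\ge c'>0$, uniformly in $z$.

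Beams at different points $z$ are orthogonal up to $O(h^\infty)$, because the points are $r$-separated. Each $\Xi_z$ arises from its beam by the same operator $\int_{-s}^se^{iE\sigma_zt}V(t)\,dt$, whose norm is at most $2s$. Thus $\sum_z|\Xi_z\rangle\langle\Xi_z|\le Cs^2$. Taking the trace with $P_I$ yields
\[
Cs^2N\ge\sum_z\|P_I\Xi_z\|^2\ge k^{\delta-O(\epsilon)} .
\]
Letting $\epsilon\to0$ in the two bounds proves Theorem 1.

{\it Proof of Theorem 2.} We first produce a level near $E_*$. Take a periodic orbit with exponent $\lambda'$ close to $\lambda$, and a point $z\in\Sigma$ homoclinic to it. This point is good, and $\tau_\pm=T/(2\lambda')+O(1)$. Choose leads with $\phi_i-\phi_j=\pi-\theta$, and put $E=\theta/[2(\tau_++\tau_-)]$. Then $\zeta_j^+=\zeta_i^-$.

Let $u$ be a coherent state centred in the subarcs that (C3) provides for exit $j$ and entrance $i$. Cut it off smoothly to the middle halves of these subarcs to obtain $u_j^+$ and $u_i^-$. For large $L$, Eq.~(\ref{xi}) holds, and so does Eq.~(\ref{quasi}). As $\kappa$ is arbitrary, there is a level at $E+o(1/T)$. Hence $\limsup E_g/E_*\le1$.

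Conversely, suppose that there are levels with $|E|\le xE_*$, $x<1$, for arbitrarily large $k$. We use a phase space form of the convexity argument of Ref.~\cite{vanHeck}. Choose the gauge so that $|\phi_j|\le(\pi-\theta)/2$. On ${\cal S}_\pm$ we have $\mp{\rm Im}\,\zeta^\pm_j(t_\pm)=\cos(\phi_j\mp2Et_\pm)\ge c$. This implies the matrix inequality $\mp\sigma_y\ge c/2-C\Pi_\pm$ there.

Let $f$ be the function of $\varrho$ that falls linearly from 1 at $r/(4\Lambda^2)$ to 0 at $2r$ and is constant elsewhere. By Eq.~(\ref{double}), $f\circ G-f$ is negative only in ${\cal S}_+$ and positive only in ${\cal S}_-$. On ${\cal A}\setminus({\cal S}_+\cap{\cal S}_-)$ the map $G$ changes $\varrho$ by a factor of at least 2, so $|f\circ G-f|\ge c$ there. Equation (\ref{sections}), and Eq.~(\ref{transport}) with $b=f\sigma_y$, now give
\[
c\mu({\cal A})\le\mu\big((f\circ G-f)\sigma_y\big)+\frac{C}{T^2}\le\frac CT\,\mu(\varrho\le2\Lambda r)+\frac{C}{T^2}.
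\]
By Eq.~(\ref{core}), $\mu(\varrho\le2\Lambda r)\ge c$. Let $X$ be a cutoff to the $Cr$-neighbourhood of the middle parts of the trapped flights. Averaging Eq.~(\ref{transport}) as before, we find $\|X\psi\|^2\ge c$, with $c$ independent of $\epsilon$.

This contradicts the uncertainty principle. Fix an integer $n$ and take $\epsilon\ll1/n$. We claim that $Y=XV(t)X$ tends to zero in norm for $s\le t\le ns$. Divide phase space smoothly into cells of size $e^{C't}r$, with $C'$ large. By (S1), $Y^*Y$ couples only neighbouring cells, so it suffices to estimate $Y$ on a single cell.

The cell and its image have size $h^{1/2-O(n\epsilon)}$, so (S2) applies. By (C2), the stable and unstable leaves in them are straight and parallel to within $r$. The right factor $X$ therefore confines $p$ to within $Ck^{2\epsilon}$ of a porous set, and the left factor does the same for $J_ty$. Equation (\ref{fup}) gives $\|Y\|\le C(k^{4\epsilon}/J_t)^\beta+o(1)$, which tends to zero.

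The positive operators $V(-ls)X^2V(ls)$, $l=1,\dots,n$, thus have products that tend to zero in pairs. Their sum has norm at most $1+o(1)$. By Eq.~(\ref{duhamel}), each has the expectation $\|X\psi\|^2+o(1)$ in $\psi$. Hence $nc\le1$, which is false for large $n$. This proves Theorem 2.

{\it The four-arc billiard.} The walls in Ref.~\cite{LN} are arcs of discs of radius 2 centred at $(\pm3,\pm3)$. We continue them slightly past the necks and then straighten them. No disc meets the convex hull of two others, since $3\sqrt2>4$. Outside the square spanned by the centres, reflections push a ray outwards, so the trapped rays lie in the cavity. The theorems therefore apply. We show that $\lambda$ is the exponent of the diagonal orbit,
\begin{equation}
\lambda_0=\frac{{\rm arccosh}(3\sqrt2-1)}{6\sqrt2-4}=0.411\ldots .
\end{equation}

Consider a flight of length $\ell$, with angles of incidence $\alpha$ and $\alpha'$, between discs whose centres are $D$ apart. Then $\ell+2\cos\alpha+2\cos\alpha'\le D$. Assign half of each reflection to the flight. The resulting stability matrix is positive and unimodular, with diagonal entries $1+\ell/(2\cos\alpha)$ and $1+\ell/(2\cos\alpha')$. Their geometric mean is at least $(D+\ell)/(D-\ell)$.

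By the Cauchy--Schwarz inequality, as in Ref.~\cite{Wojtkowski}, the matrix multiplies the geometric mean of the components of a positive vector by at least $e^{\lambda_0\ell+b(\ell)}$, where
\[
b(\ell)={\rm arccosh}\frac{D+\ell}{D-\ell}-\lambda_0\ell .
\]
This function is convex for $\ell\ge D/3$. Its tangent at $\ell=D-4$ gives $b>0.49$ for $D=6$, and $b\ge-0.14(2-\cos\alpha-\cos\alpha')$ for $D=6\sqrt2$.

During a run of diagonal flights every reflection pushes the ray away from the diagonal. The total transverse distance travelled is therefore at most 4. The angles of these flights to the diagonal then add up to at most $\arcsin[4/(6\sqrt2-4)]<1.11$, and so do the angles of incidence inside the run. The run thus contributes at least $-0.14(2+1.11^2)>-0.46$ to $\sum b$, and the next flight more than makes up for this. Every periodic orbit has $\sum b\ge0$, so $\lambda=\lambda_0$. With $L_{\rm system}=6$ we obtain
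\begin{equation}
\frac{E_*L_{\rm system}}{\hbar v_{\rm F}}\sim\frac{3\lambda_0\,\theta}{\ln(k_{\rm F}L_{\rm system})},\qquad 3\lambda_0=1.23\ldots .
\end{equation}

Finally we compare Eq.~(\ref{weyl}) with the earlier methods. Let $\Gamma$ be the classical escape rate. A single trajectory needs a length of at least $T/(x\lambda)$ to carry a level below $xE_*$. The method of Ref.~\cite{LN} thus predicts about $k^{1-\Gamma/(x\lambda)}$ such levels, which is fewer than one for $x<\Gamma/\lambda$. Theorem 1 shows that, with a vortex, the true number is $k^{\delta+o(1)}$ for every $x$ between 0 and 1.

The usual estimate for the number of nonclassical levels is $k^{1-\Gamma/\bar\lambda}$, with $\bar\lambda$ the mean Lyapunov exponent \cite{Silvestrov}. That exponent is the partial information dimension of $K$ \cite{KG}. The exponent that actually occurs is the partial Hausdorff dimension, which is never smaller.

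\section{Conclusions and prospects}
\label{conclusions}

In the billiards considered here, and apart from opposite phases, the hard gap conjectured by Lodder and Nazarov exists precisely when the phases form no discrete vortex. It then equals $\theta\lambda/(2\ln k)$ to leading order. With a vortex, wave mechanics has the opposite effect. It creates $k^{\delta+o(1)}$ levels in each fixed fraction of the same energy range, even where the quantization of trajectories predicts none. At the level of exponents, this is the number of Planck cells needed to cover a cross section of the trapped set.

Both results are independent of the strength and profile of the pair potential. Our proofs do require a smooth profile that vanishes near the cavity, so the sharp interface of Ref.~\cite{LN} is not covered. They determine the exponent of $N$, and leave open its prefactor and the level statistics. Billiards in which trapped rays graze the walls, and three-dimensional cavities, also remain to be treated.

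\end{document}
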